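# The unconditional uniqueness for the energy-critical Yang–Mills equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hyperbolic Yang–Mills equation in the energy-critical dimension $1+4$. We prove that, in the temporal gauge, a solution which is continuous in time with values in the local energy space is determined by its Cauchy data. No smallness, symmetry or auxiliary space-time bound is assumed. In particular, the temporal solutions of Oh and Tataru are the only ones in this class. The main step is a gain of integrability for weak solutions, which rests on an endpoint Strichartz estimate in a Morrey-type norm.

**Contents.** 1. Introduction. 2. Proof of the Main Theorem. 3. Comparison with Smooth Solutions. 4. Higher Integrability of Weak Solutions. 5. Multilinear Estimates. Appendix A. Miscellaneous Lemmas.

## 1. Introduction

Let $G$ be a compact semisimple Lie group of unitary matrices, and equip its Lie algebra $\mathfrak g$ with the invariant inner product $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}(XY^*)$. The Yang–Mills equation for a $\mathfrak g$-valued one-form $A$ on Minkowski space $\mathbb R^{1+d}$ is
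$$D^\alpha F_{\alpha\beta}=0,\qquad D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,],\quad F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta].\tag{1.1}$$
With $a=(A_1,\dots,A_d)$ and $E_j=F_{0j}$, it reads
$$\partial_ta_j=E_j+D_jA_0,\qquad D_0E_j=D_kF_{kj},\qquad D_jE_j=0,\tag{1.2}$$
and the Cauchy data are $(a,E)(0)$. The equation is invariant under the gauge transformations $g\cdot A=gAg^{-1}-dg\,g^{-1}$ and the scaling $A\mapsto\ell A(\ell t,\ell x)$. The scaling preserves the $\dot H^{(d-2)/2}$ norm, so (1.1) is energy-subcritical for $d=3$ and energy-critical for $d=4$. From now on, $d=4$.

Finite energy solutions in three dimensions were constructed by Klainerman and Machedon [11]. In four dimensions, Krieger and Tataru [15] proved global well-posedness for small energy. Oh and Tataru then obtained local solutions for large data, including temporal ones in every topological class, and proved the threshold theorem [18, 19, 20]. The rough solutions in these four-dimensional works are limits of smooth ones. This leaves the question of whether other solutions in the energy class can share their data. We show that there are none.

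**Theorem 1.1.** *For given Cauchy data, (1.1) has at most one distributional solution on $[0,T]\times\mathbb R^4$ with*
$$A_0=0,\qquad (a,\partial_ta)\in C([0,T];H^1_{\rm loc}\times L^2_{\rm loc}).$$

Theorem 1.1 follows from a local statement, which holds in any gauge and needs neither continuity in time nor an energy inequality. Put $I=[0,1]$ and $B_R=\{|x|<R\}$. Under the bounds below, (1.2) makes $(a,E)$ weakly continuous in time, so the data are well defined.

**Theorem 1.2.** *There is $\kappa_0>0$ with the following property. Let $A,A'$ be distributional solutions on $I\times B_{10}$ with the same Cauchy data, both satisfying*
$$\|A\|_{L^\infty(I;H^1(B_{10}))}+\|\partial_ta\|_{L^\infty(I;L^2(B_{10}))}\le\kappa_0.$$
*Then $A'=g\cdot A$ on $I\times B_1$ for some $g\in H^1(I\times B_1;G)$ with $g|_{t=0}=1$.*

Uniqueness without auxiliary norms is called unconditional, after Kato [9]. For wave equations it was studied by Planchon [21] for power nonlinearities, by Masmoudi and Nakanishi [16] for the three-dimensional Maxwell–Klein–Gordon and Maxwell–Dirac systems, and by Masmoudi and Planchon [17] for wave maps in high dimensions. For Schrödinger equations at critical regularity, see [4, 5, 6]. Chan and Hong [3] treat the four-dimensional Yang–Mills heat flow. To our knowledge, no such result was available for (1.1) in the energy-critical dimension, even for small data.

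The usual approach is to show that an arbitrary solution obeys the space-time bounds of the existence theory. For (1.1), those bounds come from a parametrix whose construction already requires them. The energy alone puts the nonlinearity in $L^\infty_t\dot H^{-1}_x$, which is a full derivative short. We show that a small fraction of this derivative can be recovered, and that a small fraction is enough.

## 2. Proof of the Main Theorem

### 2.1. Outline of the Proof

After localization and a change of gauge, $A$ is small and $\operatorname{div}a=0$. The proof then has two parts.

**Part 1: The Comparison Part.** The smooth flow of [15] is Lipschitz in $\dot H^{1-\varepsilon}\times\dot H^{-\varepsilon}$. By symplectic duality, its linearization is bounded in $\dot H^{\varepsilon}\times\dot H^{\varepsilon-1}$. We mollify the weak solution at time $s$, evolve the result by the smooth flow, and differentiate in $s$, as in Bressan's error estimate for Lipschitz semigroups [2]. The derivative is small up to gauge, provided that the nonlinearity lies in $L^1_t\dot H^{\varepsilon-1}_x$. This holds locally once $A\in L^2_tL^r_x$ for a suitable $r>4$. Section 3 contains this part.

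**Part 2: The Estimate Part.** In Sections 4 and 5 we obtain that integrability. We measure the solution in a Strichartz and $V^2$ norm half a derivative below the energy, where the norm is finite for every weak solution. We then prove that its high-frequency tail is bounded by a small multiple of a weighted sum of the tails. This forces the tail to decay like a power of the frequency.

The inequality must be linear in the space-time norm. To arrange this, we restart Duhamel's formula on frequency-dependent intervals, in the spirit of [13], and use the energy bound at each restart. A second difficulty is that high frequencies produce low-frequency fields, which act back on high frequencies. As in [12, 14], we place part of these fields in $L^1_tL^\infty_x$. The sum over the low frequencies converges because our Strichartz norm is square-summable over spatial scales.

### 2.2. The Uniqueness for Small Weak Solutions

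The letters $\lambda,\mu,\nu,\theta,K,L$ denote powers of $2$. We write $f_\lambda=P_\lambda f$ for the spatial Littlewood–Paley pieces and $\mathbb P$ for the projection onto divergence-free fields. We realize $\dot H^1$ inside $L^4$. Let $\mathcal H^m$ be the space of pairs of divergence-free fields in $(\dot H^1\cap\dot H^m)\times H^{m-1}$. We use the following existence theorem and weak Lipschitz bound.

**Theorem 2.1** (Krieger–Tataru [15]). *Let $\sigma<1$ be sufficiently close to $1$, and let $m$ be large. Data $(a,\partial_ta)(0)\in\mathcal H^m$ that are sufficiently small in $\dot H^1\times L^2$ generate a unique global solution of (1.1) with $(a,\partial_ta)\in C(\mathbb R;\mathcal H^m)$ and $A_0(t)\in\dot H^1$. Its $\dot H^1\times L^2$ norm is bounded by a constant times that of the data. Any two such solutions satisfy*
$$\sup_t\|(a-a',\partial_t(a-a'))(t)\|_{\dot H^\sigma\times\dot H^{\sigma-1}}\lesssim\|(a-a',\partial_t(a-a'))(0)\|_{\dot H^\sigma\times\dot H^{\sigma-1}}.$$

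Fix $0<\varepsilon\le1/200$ such that $\sigma=1-\varepsilon$ is allowed, and set
$$\frac1p=\frac{3-\varepsilon}4,\qquad\frac1q=\frac{2-\varepsilon}4,\qquad\frac1r=\frac{1-\varepsilon}4.$$
Then $L^r\cdot L^2\subset L^p\subset\dot H^{\varepsilon-1}$, $\dot W^{1,p}\subset\dot H^\varepsilon\subset L^q$, and $\dot W^{1,q}\subset L^r$.

**Definition 2.2.** The class $\mathcal W_\kappa$ consists of the connections on $I\times\mathbb R^4$ that solve (1.1) on $I\times B_9$ and satisfy
$$\operatorname{div}a=0,\qquad\|A\|_{L^\infty\dot H^1}+\|\partial_ta\|_{L^\infty L^2}\le\kappa.$$

Throughout, $\kappa$ is sufficiently small, and implicit constants do not depend on it. The two parts of the proof give the following propositions.

**Proposition 2.3.** *Every $A\in\mathcal W_\kappa$ belongs to $L^2(I;L^r(B_6))$.*

**Proposition 2.4.** *Let $A\in\mathcal W_\kappa$. There are smooth connections $\bar A^n$, determined by $n$ and $(a,E)(0)|_{B_9}$, and Lipschitz maps $h_n:I\times B_1\to G$ with $h_n|_{t=0}=1$, such that*
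$$h_n\cdot A-\bar A^n\to0\quad\text{in }L^2(I\times B_1).$$

**Proof of Theorem 1.2.** Multiply $A$ and $A'$ by a cutoff in $C_c^\infty(B_{10})$ equal to $1$ on $B_9$. Apply Lemma A.1 to both, with the same gauge transformation at $t=0$. We may thus assume that $A,A'\in\mathcal W_\kappa$ have the same data on $B_9$.

Proposition 2.4 gives maps $h_n,h_n'$ with a common $\bar A^n$. For $g_n=(h_n')^{-1}h_n$ we have $g_n\cdot A-A'\to0$ in $L^2$, that is,
$$dg_n=g_nA-A'g_n+o(1)\quad\text{in }L^2(I\times B_1).$$
A subsequence of $g_n$ converges weakly in $H^1$ and almost everywhere. Its limit $g$ satisfies $A'=g\cdot A$ and $g|_{t=0}=1$. ∎

**Proof of Theorem 1.1.** Let $A,A'$ be two solutions with the same data, and fix $M>0$. Their trajectories are compact in $H^1(B_M)\times L^2(B_M)$. Hence the functions $|\nabla a|^2+|\partial_ta|^2+|a|^4$, for $t\in[0,T]$, are uniformly integrable on $B_M$, and likewise for $a'$. This is the spatial counterpart of the uniform in time frequency localization used in [4, 6].

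Take $\ell=T/n$ with $n$ large. After rescaling, both solutions satisfy the smallness condition of Theorem 1.2 on every cylinder $[t_0,t_0+\ell]\times B(x_0,10\ell)$ in $[0,T]\times B_M$. Since $A_0=A_0'=0$, the map $g$ in that theorem has $\partial_tg=0$, so $g=1$. By induction on $k$, the solutions agree on $[0,k\ell]\times B_{M-10k\ell}$. They therefore agree on $[0,T]\times B_{M-10T}$. Let $M\to\infty$. ∎

## 3. Comparison with Smooth Solutions

### 3.1. The Linearized Flow at Low Regularity

Put $\mathcal K_aW=\nabla\Delta^{-1}[a_j,W_j]$. Recall the product law
$$\dot H^{s_1}\cdot\dot H^{s_2}\subset\dot H^{s_1+s_2-2}\qquad(s_1,s_2<2,\ s_1+s_2>0).\tag{3.1}$$
By (3.1) and Sobolev's inequality, $\mathcal K_a$ has norm $O(\|a\|_{\dot H^1})$ on $\dot H^s$ for $-1<s\le0$, and on $L^q$.

For a solution on all of $\mathbb R^4$ with $\operatorname{div}a=0$, put $e=\mathbb PE$. The first and last equations of (1.2) give
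$$E+\mathcal K_aE=e,\qquad\nabla A_0+\mathcal K_a\nabla A_0=\mathcal K_aE,\qquad\partial_ta=e+\mathbb P[a,A_0],\tag{3.2}$$
and also
$$\nabla A_0+\mathcal K_a(2\nabla A_0+[a,A_0])=\mathcal K_a\partial_ta.\tag{3.3}$$
When $a$ is small in $\dot H^1$, Neumann series and elliptic regularity solve (3.2) in terms of $(a,e)$, and (3.3) in terms of $(a,\partial_ta)$. Thus these two pairs are smoothly equivalent coordinates on $\mathcal H^m$. In the coordinates $(a,e)$, the evolution is the linear wave equation plus a smooth map into $\mathcal H^m$. Consequently, the solutions of Theorem 2.1 depend smoothly on their data.

**Lemma 3.1.** *Let $A$ be a solution from Theorem 2.1, with data in every $\mathcal H^m$ and of size $O(\kappa)$ in $\dot H^1\times L^2$. Suppose that $b,f\in H^\infty$ satisfy, at time $s$,*
$$\operatorname{div}b=0,\qquad D_jf_j+[b_j,E_j]=0.\tag{3.4}$$
*Then the derivative $\delta A$ of the flow in the direction $(\delta a,\delta E)(s)=(b,f)$ satisfies*
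$$\sup_t\|\delta A(t)\|_{L^q}\lesssim\|\nabla b\|_{L^p}+\|f\|_{L^p}.$$

**Proof.** Linearize (3.2) and (3.3). By (3.1), the Neumann series converge in both $L^2$ and $\dot H^{\gamma-1}$ for $0<\gamma<1$. This gives
$$\|\delta A_0\|_{\dot H^\gamma}+\|\partial_t\delta a-\delta e\|_{\dot H^{\gamma-1}}\lesssim\|\delta a\|_{\dot H^\gamma}+\min\big(\|\delta e\|_{\dot H^{\gamma-1}},\|\partial_t\delta a\|_{\dot H^{\gamma-1}}\big).\tag{3.5}$$
Take difference quotients in Theorem 2.1 and use (3.5) with $\gamma=1-\varepsilon$. The linearized flow of $(a,e)$ is then bounded on $\dot H^{1-\varepsilon}\times\dot H^{-\varepsilon}$, between any two times.

The linearized equation is $D^\alpha\delta F_{\alpha\beta}+[\delta A^\alpha,F_{\alpha\beta}]=0$. If $\delta'A$ is a second solution, then
$$\partial^\alpha\langle\delta F_{\alpha\beta},\delta'A^\beta\rangle=\langle F_{\alpha\beta},[\delta A^\alpha,\delta'A^\beta]\rangle+\tfrac12\langle\delta F_{\alpha\beta},\delta'F^{\alpha\beta}\rangle.$$
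The right side is symmetric in the two solutions. Choose $(\delta'a,\delta'e)(t)$ divergence-free and Schwartz. Then $\delta a$ and $\delta'a$ stay in $L^2$, since their time derivatives do. The spatial flux is in $L^2\cdot L^4\subset L^{4/3}$, so it contributes nothing at infinity. Hence
$$\int\langle\delta e,\delta'a\rangle-\langle\delta a,\delta'e\rangle\,dx$$
is conserved. By duality,
$$\|(\delta a,\delta e)(t)\|_{\dot H^\varepsilon\times\dot H^{\varepsilon-1}}\lesssim\|(b,\mathbb Pf)\|_{\dot H^\varepsilon\times\dot H^{\varepsilon-1}}.$$
Now use (3.5) with $\gamma=\varepsilon$ and Sobolev embedding. ∎

### 3.2. Proof of Proposition 2.4

We use Proposition 2.3, whose proof is independent of this section, and the operator $\mathcal T_a$ of Lemma A.2.

*Step 1: Smooth data.* Choose $\varphi\in C_c^\infty(B_8)$ equal to $1$ near $\overline{B_7}$. Since $\int a\cdot\nabla\varphi=0$, Bogovskiĭ's operator [1] on the annulus $7<|x|<8$ corrects $\varphi a$ to a divergence-free field $\hat a$. This field is supported in $\overline{B_8}$ and equals $a$ on $B_7$. With $\mathcal S_n$ a compactly supported spatial mollifier of small radius tending to $0$, set
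$$a^n=\mathcal S_n\hat a,\qquad A_0^n=\mathcal S_nA_0,\qquad\tilde E=\mathcal S_n(\varphi E).$$
In Steps 1–3, $D$ and $F$ refer to $A^n=(A_0^n,a^n)$. Define
$$\Gamma=D_j\tilde E_j,\qquad W=\mathcal T_{a^n}\Gamma,\qquad E^n=\tilde E-W.$$
Then $D_jE^n_j=0$. The pair $(a^n,E^n)$ has size $O(\kappa)$ in $\dot H^1\times L^2$ and is Lipschitz in time with values in every $H^m$.

*Step 2: The residual.* Put
$$Y_j=\partial_ta_j^n-E_j^n-D_jA_0^n,\qquad Z_j=D_0E_j^n-D_kF_{kj}.$$
Let $\tilde Y,\tilde Z$ be the same expressions with $\tilde E$ in place of $E^n$. Since $D_jD_kF_{kj}=0$,
$$D_0\Gamma=D_j\tilde Z_j+[\tilde Y_j,\tilde E_j],\qquad0=D_jZ_j+[Y_j,E_j^n].\tag{3.6}$$

On $B_5$, the linear terms in $\tilde Y$, $\tilde Z$ and $\Gamma$ cancel by (1.2). What remains are differences between mollified products and products of mollifications. By Proposition 2.3, each product in $\nabla\tilde Y$, $\tilde Z$ and $\Gamma$ has the form $L^2L^r\cdot L^\infty L^2$. Dominated convergence gives, on $I\times B_5$,
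$$\tilde Y\to0\ \text{ in }L^2W^{1,p},\qquad\tilde Z,\Gamma\to0\ \text{ in }L^2L^p.$$
Lemma A.2 then gives $W\to0$ in $L^2W^{1,p}$ there.

Both $L^4\cdot L^p$ and $L^2\cdot L^q$ embed in $W^{-1,p}$. So (3.6) gives $\partial_t\Gamma\to0$ in $L^2W^{-1,p}(B_5)$, and (A.1) gives $\partial_tW\to0$ in $L^2L^p(B_5)$. As $Y=\tilde Y+W$ and $Z=\tilde Z-D_0W$, we obtain
$$\omega_n(s):=\|Y(s)\|_{W^{1,p}(B_5)}+\|Z(s)\|_{L^p(B_5)}\to0\quad\text{in }L^2(I).\tag{3.7}$$

*Step 3: Extension of the residual.* Fix $s$, and let $\eta\in C_c^\infty(B_5)$ equal $1$ on $B_4$. Define $\phi_1\in\dot H^1$ by $(1+\mathcal K_{a^n})\nabla\phi_1=(1-\mathbb P)(\eta Y)$, and put
$$b=\eta Y-D\phi_1,\qquad f=\eta Z-\mathcal T_{a^n}(Z\cdot\nabla\eta)-[E^n,\phi_1].$$
By (3.6), the pair $(b,f)$ satisfies (3.4). Lemma A.2 and the bound for $\mathcal K_{a^n}$ on $L^q$ give
$$(Y,Z)=(b,f)+(D\phi_1,[E^n,\phi_1])\ \text{ on }B_4,\qquad\|\nabla b\|_{L^p}+\|f\|_{L^p}+\|\phi_1\|_{L^r}\lesssim\omega_n(s).\tag{3.8}$$

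*Step 4: Variation of the starting time.* Let $A^s$ be the smooth solution with data $(a^n,E^n)(s)$ at time $s$, and put $\bar A^n=A^s|_{s=0}$. Let $\delta A^s$ be the solution of Lemma 3.1 along $A^s$ with data $(b,f)$. Now $D$ refers to $A^s$.

For almost every $s$, the derivative $\partial_sA^s$ solves the linearized equation. Its data at $t=s$ are
$$(Y,Z)+(D\phi_0,[E^n,\phi_0]),\qquad\phi_0=A_0^n(s)-A_0^s(s).$$
Define $\phi^s$ by
$$D_0\phi^s=\partial_sA_0^s-\delta A_0^s,\qquad\phi^s(s)=\phi_0+\phi_1.$$
The linearized solution $\Xi=\partial_sA^s-\delta A^s-D\phi^s$ has $\Xi_0=0$, and by (3.8) its data vanish on $B_4$. Its linearized curvature obeys Maxwell's equations with terms of order zero in itself and $\Xi$, and $D_0\Xi_j$ is its linearized electric field. The local energy estimate and Gronwall's inequality show that $\Xi=0$ for $|x|<4-|t-s|$. In particular, $\Xi=0$ on $I\times B_1$.

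For fixed $n$, all these functions are smooth in $(t,x)$, measurable in $s$, and bounded uniformly in $s$. Solve $\partial_sg^s=g^s\phi^s$ with $g^0=1$. On $I\times B_1$,
$$\partial_s(g^s\cdot A^s)=g^s(\partial_sA^s-D\phi^s)(g^s)^{-1}=g^s\,\delta A^s\,(g^s)^{-1}.$$
By Lemma 3.1, (3.7) and (3.8),
$$\sup_{s,t\in I}\|(g^s\cdot A^s-\bar A^n)(t)\|_{L^2(B_1)}\lesssim\int_I\omega_n\to0.$$

Finally, put $h_n(t)=g^t(t)$. The chain rule gives
$$h_n\cdot A^n=(g^s\cdot A^s)\big|_{s=t}-h_n\phi_1h_n^{-1}\,dt.$$
The last term tends to zero in $L^2(I\times B_1)$ by (3.8), and $A^n\to A$ in that space. ∎

## 4. Higher Integrability of Weak Solutions

### 4.1. Function Spaces and Linear Estimates

Define the translation-invariant norms
$$m_R(f)=R^{-1}\sup_x\|f\|_{L^2(B(x,R))},\qquad\|f\|_{\mathcal M}^2=\sum_{R\in2^{\mathbb Z}}m_R(f)^2.$$
Cutting space into cubes adapted to the kernel of the projection gives
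$$\lambda^{-1}\|f_\lambda\|_\infty\lesssim\|f_\lambda\|_{\mathcal M}\lesssim\lambda\|f_\lambda\|_2,\tag{4.1}$$
$$\|P_\lambda(fg)\|_2\lesssim\lambda\,m_{1/\lambda}(f)\|g\|_2,\qquad\|P_\lambda(fg)\|_\infty\lesssim\lambda^2m_{1/\lambda}(f)\,m_{1/\lambda}(g).\tag{4.2}$$
With $\Lambda=\min(\mu/\nu,\nu/\mu)$, it follows that
$$\|f_\mu g_\nu\|_{\dot H^{-1}}\lesssim\Lambda\|f_\mu\|_{\mathcal M}\|g_\nu\|_2,\qquad\sum_\lambda\lambda^{-2}\|P_\lambda(f_\mu g_\nu)\|_\infty\lesssim\Lambda\|f_\mu\|_{\mathcal M}\|g_\nu\|_{\mathcal M}.\tag{4.3}$$
Indeed, for $\mu\sim\nu$ we sum (4.2). Otherwise the product has frequency $\sim\max(\mu,\nu)$, and we use (4.1) or the bound $\|fg_\nu\|_2\lesssim\nu\|f\|_{\mathcal M}\|g_\nu\|_2$, which is dual to (4.2).

Let $\mathcal Z$ consist of the dyadic sums $g=\sum_{R\ge1}g_R$, with each $g_R$ supported in some ball of radius $R$. Its norm is $\inf(\sum R^2\|g_R\|_2^2)^{1/2}$. For functions of frequency $\sim1$, testing against $\mathcal Z$ gives a norm equivalent to that of $\mathcal M$.

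**Lemma 4.1.** *Let $U(t)=e^{-it|\nabla|}\tilde P$, where $\tilde P$ is a smooth cutoff to $|\xi|\sim1$. Then $\|U(t)f\|_{L^2_t\mathcal M}\lesssim\|f\|_2$, and*
$$\Big\|\int U(s)^*g(s)\,ds\Big\|_2+\Big\|\int_{s<t}U(t)U(s)^*g(s)\,ds\Big\|_{L^2_t\mathcal M}\lesssim\|g\|_{L^2_t\mathcal Z}.$$

**Proof.** We use the following case of the abstract theorem of Keel and Tao [10, Theorem 10.1]. If $U(t)$ is uniformly bounded on $L^2$ and
$$\|U(t)U(s)^*\|_{X\to X^*}\lesssim|t-s|^{-3/2},$$
then the three estimates hold with $(L^2,X)_{2/3,2}$ and its dual in place of $\mathcal Z$ and $\mathcal M$.

Take $X$ to be the space of the same sums, with norm $\inf\sum R^{3/2}\|g_R\|_2$. The $J$-method, with parameter $R^{-3/2}$, gives $\mathcal Z\subset(L^2,X)_{2/3,2}$.

The kernel of $U(t)U(0)^*$ is $O(\langle t\rangle^{-3/2}\langle|t|-|x|\rangle^{-2})$. Its modulus has integral $O(|t|^{-3/2}R^3)$ over any ball of radius $R\ge1$. By Schur's test, the $L^2$ operator norm between balls of radii $R$ and $R'$ is $O(|t|^{-3/2}(RR')^{3/2})$. This is the required bound. ∎

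For $u$ of spatial frequency $\sim\lambda$, set
$$\|u\|_S=\|e^{it|\nabla|}u\|_{V^2}+\lambda^{-1/2}\|u\|_{L^2_t\mathcal M},\qquad\mathcal L=\partial_t+i|\nabla|,$$
where
$$\|w\|_{V^2}^2=\sup_t\|w(t)\|_2^2+\sup_{t_0<t_1<\cdots}\sum_j\|w(t_{j+1})-w(t_j)\|_2^2.$$
Functions on $I$ are extended by zero. For disjoint intervals $J$,
$$\Big\|\sum_J1_Ju\Big\|_S^2\lesssim\sum_J\|1_Ju\|_S^2.\tag{4.4}$$

**Lemma 4.2.** *Let $\rho\ge1$ be integrable on $I$. Let $u\in C(I;L^2)$ have frequency $\sim\lambda$, with $\mathcal Lu\in L^1(I;L^2)$. Then*
$$\|u\|_S\lesssim\|\rho^{1/2}u\|_{L^2_{t,x}}+\sup_v\Big|\int_I(\mathcal Lu,v)_{L^2}\,dt\Big|,$$
*where $v$ has frequency $\sim\lambda$ and $\|v\|_S+\|\rho^{1/2}v\|_{L^2_{t,x}}\le1$.*

**Proof.** Partition $I$ into intervals $I_j$ with $1\le\int_{I_j}\rho\le2$. Let $t_j$ minimize $\|u(t)\|_2$ on $\overline{I_j}$. On $I_j$, write $u$ as the free wave with data $u(t_j)$ plus the Duhamel integral $w$ from $t_j$. Since $\sum\|u(t_j)\|_2^2\le\int\rho\|u\|_2^2$, Lemma 4.1 and (4.4) control the free waves.

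As $w(t_j)=0$, the $V^2$ part of $\|w\|_S$ is bounded by the increments over disjoint intervals $J$, each contained in one $I_j$. By duality, these are obtained by pairing $\mathcal Lu$ with
$$v=\sum_J1_Je^{-it|\nabla|}\phi_J,\qquad\sum_J\|\phi_J\|_2^2=1.$$
Such a $v$ is admissible up to a constant.

For the other part of $\|w\|_S$, rescale to $\lambda=1$ and pair $w$ with $g$ in the unit ball of $L^2\mathcal Z$. By Fubini's theorem, this pairs $\mathcal Lu$ with a function $v$. On either side of $t_j$, it is the adjoint Duhamel integral of $g$, started at the corresponding endpoint of $I_j$. Lemma 4.1, applied also to each increment, gives $\|1_{I_j}v\|_S\lesssim\|g\|_{L^2(I_j;\mathcal Z)}$. By (4.4) and $\int_{I_j}\rho\le2$, this $v$ is again admissible up to a constant. ∎

Taking $\rho$ equal to a constant $M$ gives
$$\|u\|_S\lesssim M^{1/2}\|u\|_{L^2_{t,x}}+M^{-1/2}\|\mathcal Lu\|_{L^2_{t,x}}.\tag{4.5}$$
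The same proof gives (4.5) for functions on the whole time axis, for every $M>0$.

### 4.2. The Localized Equation

Choose $\varphi_0\in C_c^\infty((-1,1)^4)$ with $\sum_{j\in\mathbb Z^4}\varphi_0(x-j)=1$, and put
$$\varphi_k(x)=\sum_{|j|\le64k}\varphi_0(16x-j),\qquad k=1,2.$$
These cutoffs are supported in $B_9$. Moreover, $\varphi_{k+1}=1$ near $\operatorname{supp}\varphi_k$, and $\varphi_2=1$ on $B_7$. For $A\in\mathcal W_\kappa$, define
$$u^k=\mathbb P\big(|\nabla|(\varphi_ka)+i\varphi_kE\big),\qquad a^k=P_{>1}\mathbb P(\varphi_ka)=|\nabla|^{-1}P_{>1}\operatorname{Re}u^k.$$
Here $i$ and $\operatorname{Re}$ refer to the complexification of $\mathfrak g$. Since $\operatorname{div}(\varphi_ka)=a\cdot\nabla\varphi_k$,
$$\|u^k\|_{L^\infty L^2}+\|\varphi_ka-a^k\|_{L^\infty H^2}\lesssim\kappa.\tag{4.6}$$

Put $\mathcal Q(b,c)_j=2[b_l,\partial_lc_j]-[b_l,\partial_jc_l]$. Then $D_lF_{lj}=\Delta a_j+\mathcal Q(a,a)_j+[a_l,[a_l,a_j]]$, and (1.2) gives
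$$\mathcal Lu^k=\mathbb P\Big(i\varphi_k\mathcal Q(a,a)+|\nabla|(\varphi_k[a,A_0])+i\varphi_k\big([a_l,[a_l,a]]-[A_0,E]\big)-|\nabla|(A_0\nabla\varphi_k)+i[\varphi_k,\Delta]a\Big).\tag{4.7}$$
For $k=0,1$, we define $H^k$ by writing this as
$$\mathcal Lu^k=i\,\mathbb P\mathcal Q(a^k,a^{k+1})+H^k.\tag{4.8}$$

For $\lambda,L\ge2$, let
$$\alpha_\lambda=\lambda^{-1}\sum_{k=0}^2\|u_\lambda^k\|_S^2,\qquad\Theta_L=L^{-1/20}+\sum_{\lambda\ge2}\min(1,\lambda/L)^{1/20}\alpha_\lambda.$$
The right side of (4.7) is $O(\kappa)$ in $L^\infty H^{-1}$. Thus (4.5) with $M=\lambda$ gives
$$\sum_\lambda\alpha_\lambda\lesssim\kappa^2.\tag{4.9}$$
We also note that $\Theta_K\le(L/K)^{1/20}\Theta_L$ for $K\le L$. The following estimate is proved in Section 5.

**Proposition 4.3.** *For every $A\in\mathcal W_\kappa$ and $L\ge2$,*
$$\sum_{\lambda\ge L}\lambda^{-1}\|u_\lambda^0\|_S^2\lesssim\kappa\,\Theta_L.\tag{4.10}$$

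**Proof of Proposition 2.3.** Let $T_L$ be the supremum over $A\in\mathcal W_\kappa$ of the left side of (4.10). It is finite by (4.9).

The class $\mathcal W_\kappa$ is preserved by
$$A\mapsto\tfrac1{16}A\big(t_0+\tfrac t{16},\,x_0+\tfrac x{16}\big),\qquad0\le t_0\le\tfrac{15}{16},\quad|x_0|\le8.$$
The $S$ norm is scale-invariant, and $u^k$ is linear in the cutoff. Split $\varphi_1,\varphi_2$ into their summands and $I$ into sixteen intervals. This gives $\sum_{\lambda\ge K}\alpha_\lambda\lesssim T_{K/16}$ for $K\ge32$. Hence (4.9) and (4.10) imply
$$T_L\lesssim\kappa\Big(L^{-1/20}+\sum_{2\le K\le L}(K/L)^{1/20}T_K\Big).$$
The finite number $Y_M=\max_{L\le M}L^{1/40}T_L$ therefore satisfies $Y_M\lesssim\kappa(1+Y_M)$. For small $\kappa$ we conclude that $\alpha_\lambda\lesssim\lambda^{-1/40}$.

By (4.1) and (4.6),
$$\|P_\lambda(\varphi_2a)\|_{L^2L^\infty}\lesssim\lambda^{1-1/80},\qquad\|P_\lambda(\varphi_2a)\|_{L^2L^2}\lesssim\lambda^{-1}.$$
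Interpolation gives $\|P_\lambda(\varphi_2a)\|_{L^2L^r}\lesssim\lambda^{\varepsilon-1/160}$, which is summable. Thus $a\in L^2L^r(B_7)$.

Finally, on $B_9$, (1.2) gives
$$\operatorname{div}E=-[a_j,E_j],\qquad\Delta A_0=[a_j,E_j-\partial_jA_0].\tag{4.11}$$
So $\Delta A_0\in L^2L^p(B_7)$, and $A_0\in L^2W^{2,p}(B_6)\subset L^2L^r(B_6)$. ∎

## 5. Multilinear Estimates

### 5.1. Cubic and Elliptic Terms

**Lemma 5.1.** *For $k=0,1$ and $L\ge2$,*
$$\int_I\Big(\sum_{\lambda\ge L}\lambda^{-2}\|H_\lambda^k\|_2^2\Big)^{1/2}dt\lesssim\kappa\,\Theta_L,\tag{5.1}$$
$$\int_I\sum_\mu\mu^{-2}\big\|P_\mu\mathcal Q(a^k_{\le L},a^{k+1}_{\le L})\big\|_\infty\,dt\lesssim L\,\Theta_L.\tag{5.2}$$

**Proof.** We work at a fixed time. Put $\beta_\nu=\min(1,\nu/L)^{1/4}$ and
$$\|f\|_{\mathcal B}^2=\sum_\nu\beta_\nu^2\|f_\nu\|_{\mathcal M}^2,\qquad\|g\|_{s,j}^2=\sum_\nu\nu^{2s}\beta_\nu^{2j}\|g_\nu\|_2^2,\qquad y^2=L^{-1/2}+\sum_{l=0}^2\||\nabla|^{-1}u^l\|_{\mathcal B}^2.$$
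By (4.1), $\|f\|_{\mathcal B}\lesssim\|f\|_{1,1}$ and $\int_Iy^2\lesssim\Theta_L$.

Sum (4.3) over $\mu$ and $\nu$, bounding the output weight by its value at $\max(\mu,\nu)$. Moving the weights costs at most $\Lambda^{-1/4}$, so
$$\|fg\|_{-1,j+1}\lesssim\|f\|_{\mathcal B}\|g\|_{0,j}\quad(j=-1,0,1),\qquad\|fg-f_{\le L}g_{\le L}\|_{\dot H^{-1}}\lesssim\|f\|_{\mathcal B}\|g\|_2,\tag{5.3}$$
$$\sum_\mu\mu^{-2}\|P_\mu(f_{\le L}g_{\le L})\|_\infty\lesssim L\|f\|_{\mathcal B}\||\nabla|^{-1}g\|_{\mathcal B}.\tag{5.4}$$
Estimate (5.4) proves (5.2). The dual of the case $j=-1$ is
$$\|fg\|_{0,1}\lesssim\|f\|_{\mathcal B}\|g\|_{\dot H^1}.\tag{5.5}$$

For (5.1), it suffices to bound the integrand by $C\kappa y^2$. By (4.6), $\|\varphi_la\|_{\mathcal B}\lesssim y$ for each $l$. Multiply (4.11) by $\varphi_l$. The commutators are $O(\kappa)$ in $L^2$, and frequencies $\le1$ carry a weight at most $L^{-1/4}\le y$. So (5.3) gives
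$$\|\varphi_lA_0\|_{1,1}+\|(1-\mathbb P)(\varphi_lE)\|_{0,1}\lesssim\kappa y.\tag{5.6}$$
Write $\varphi=\varphi_k$, $\psi=\varphi_{k+1}$ and $\Phi=\varphi A_0$. It follows that
$$\|w\|_2\lesssim\kappa,\quad\||\nabla|^{-1}w\|_{\mathcal B}\lesssim y\qquad\text{for }w=\psi E,\ \psi\nabla A_0,\ \nabla(\psi a).\tag{5.7}$$

The last two terms of (4.7) are $O(\kappa)$ in $L^2$. We have $\varphi\mathcal Q(a,a)=\mathcal Q(\varphi a,\psi a)$, and by (4.6) this differs from $\mathcal Q(a^k,a^{k+1})$ by $O(\kappa^2)$ in $L^{8/5}\subset\dot H^{-1/2}$. These terms contribute $O(\kappa L^{-1/2})$, which is acceptable.

Up to Riesz transforms, the remaining terms have the forms
$$(\psi a)\nabla\Phi,\qquad(\varphi a)(\psi a)^2,\qquad\Phi w.$$
By (5.3) and the product rule, $\|(\psi a)^2\|_{0,1}\sim\|\nabla((\psi a)^2)\|_{-1,1}\lesssim\kappa y$. Together with (5.6) and the case $j=1$ of (5.3), this bounds the first two forms.

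For the third, we have $\Delta\Phi=[f_j,g_j]+\zeta$, where $f=\varphi a$, $g=\psi(E-\nabla A_0)$ and $\|\zeta\|_2\lesssim\kappa$. Write $\Phi=\Phi'+\Phi''$, with
$$\Phi'=P_{\le1}\Phi+P_{>1}\Delta^{-1}\big([P_{\le L}f_j,P_{\le L}g_j]+P_{\le L}\zeta\big).$$
By (5.3), (5.4), (5.7) and Bernstein's inequality,
$$\|\Phi'\|_\infty\lesssim Ly^2,\qquad\|\Phi''\|_{\dot H^1}\lesssim\kappa y.$$
Thus $\Phi'w$ contributes at most $CL^{-1}\|\Phi'\|_\infty\|w\|_2\lesssim\kappa y^2$. With $W=\nabla\Delta^{-1}w$,
$$\Phi''w=\operatorname{div}(\Phi''W)-W\cdot\nabla\Phi''.$$
Hence (5.3) and (5.5) give $\|\Phi''w\|_{-1,1}\lesssim\kappa y^2$. ∎

### 5.2. Null Form Estimates

Let $Q_{jl}(f,g)=\partial_jf\,\partial_lg-\partial_lf\,\partial_jg$. For scalar functions $f,g,h$ of frequencies $\mu,\lambda,\lambda'$, with $\mu\le\lambda,\lambda'$ and $\lambda\sim\lambda'$, we write
$$\mathcal N(f,g,h)=\frac1{\mu\lambda}\iint Q_{jl}(\tilde f,\tilde g)\,\tilde h\,dx\,dt.$$
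Each tilde stands for a spatial convolution with a kernel of bounded $L^1$ norm, possibly followed by complex conjugation.

We use the Coulomb gauge null structure of [11]. If $\operatorname{div}b=0$, then
$$b\cdot\nabla g=\sum_{j,l}Q_{jl}(\Delta^{-1}\partial_jb_l,g),$$
and $\int Q_{jl}(f,g)h$ is antisymmetric in its three arguments. In the pairing of $\mathcal Q(a^k,a^{k+1})$ with $\mathbb Pv$, the derivative is contracted with a divergence-free field. Hence this pairing is a sum, with bounded coefficients, of terms
$$\lambda^{-1}\mathcal N(v_\mu,u_\lambda,u_{\lambda'})\qquad\text{and}\qquad\mu^{-1}\mathcal N(u_\mu,u_{\lambda'},v_\lambda).\tag{5.8}$$
Here each $u$ is a component of $u^k$ or $u^{k+1}$, and all frequencies are at least $2$.

For a given lowest frequency $\mu$ and $\theta<1$, let $\Pi_{\le\theta}$ be a smooth cutoff to $|\tau+|\xi||\lesssim\theta^2\mu$. Put $\Pi_{\le1}=1$ and $\Pi_\theta=\Pi_{\le\theta}-\Pi_{\le\theta/2}$. We write $\Pi_*$ for either $\Pi_{\le\theta}$ or $\Pi_{\le\theta/2}$, and $R=(\theta\mu)^{-1}$.

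For $f$ of frequency $\sim\lambda$, uniformly in $\theta$,
$$\|\Pi_\theta f\|_{L^2_{t,x}}+\|(1-\Pi_*)f\|_{L^2_{t,x}}\lesssim\theta^{-1}\mu^{-1/2}\|f\|_S,\tag{5.9}$$
$$\sum_{\mu\le\lambda}\|m_R(\Pi_*f)\|_{L^2_t}^2\lesssim\lambda\|f\|_S^2.\tag{5.10}$$
The first is the standard modulation bound for $V^2$; see [8]. The second follows because (5.9) gives $\|m_R((1-\Pi_*)f)\|_{L^2_t}\lesssim\mu^{1/2}\|f\|_S$.

There is also an even positive measure $\pi_{\mu,\theta}$ of mass $O(1)$ with $\|\Pi_*f(t)\|_2\le(\pi_{\mu,\theta}*\|f\|_2)(t)$. In particular,
$$\sup_t\sum_\lambda\|\Pi_*u_\lambda(t)\|_2^2\lesssim\kappa^2.\tag{5.11}$$

**Lemma 5.2.** *Suppose that $\theta=1$, or that $f,g,h$ have Fourier support in $|\tau+|\xi||\lesssim\theta^2\mu$. For every ordering $(f_1,f_2,f_3)$ of $(f,g,h)$,*
$$|\mathcal N(f,g,h)|\lesssim\theta^{3/2}\mu\int m_R(f_1)\,\|f_2\|_2\,\|f_3\|_2\,dt.$$

**Proof.** If $\xi_1+\xi_2+\xi_3=0$, $|\xi_1|\sim\mu$ and $|\xi_2|\sim|\xi_3|\sim\lambda$, the law of cosines gives
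$$\big|\pm|\xi_1|\pm|\xi_2|\pm|\xi_3|\big|\gtrsim\mu\sin^2\angle(\xi_1,\xi_2).$$
So the three interacting frequencies lie within an angle $O(\theta)$ of one line.

Decompose $f$ into double cones of aperture $\theta$ with axes $\omega$, and restrict $g,h$ to fixed enlargements of these cones. In $Q_{jl}$, at least one derivative is orthogonal to $\omega$. Thus $\mathcal N$ is bounded by finitely many sums
$$\theta\sum_\omega\iint|f^\omega g^\omega h^\omega|,$$
where the superscripts denote sector multipliers whose kernels are bounded in $L^1$.

The Fourier support of $f^\omega$ lies in a box of size $\sim\mu\times(\theta\mu)^3$. For cubes $C$ in a grid of side $R$, the reproducing kernel of this box gives
$$\|f^\omega\|_{L^\infty(C)}\lesssim\theta^{3/2}\mu^2\sum_{C'}\langle\operatorname{dist}(C,C')/R\rangle^{-10}\|f^\omega\|_{L^2(C')}.$$
Apply Hölder's inequality on each cube, and then $\ell^\infty\times\ell^2\times\ell^2$ over the cubes in the chosen order. We get
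$$\int|f^\omega g^\omega h^\omega|\,dx\lesssim\theta^{3/2}\mu^2R\,m_R(f_1)\,\|f_2^\omega\|_2\|f_3^\omega\|_2.$$
The Cauchy–Schwarz inequality in $\omega$ finishes the proof. ∎

By telescoping, $\mathcal N$ is a sum over $\theta\le1$ of three terms. In each, one argument carries $\Pi_\theta$ and the other two carry $\Pi_*$. The remainder tends to zero by Lemma 5.2. We first treat the case of a low output frequency.

**Lemma 5.3.** *For every $K$,*
$$\sum_{\lambda\sim\lambda'\gtrsim K}\ \sum_{\mu\le\lambda,\lambda'}\lambda^{-1}|\mathcal N(v_\mu,u_\lambda,u_{\lambda'})|\lesssim\kappa\Big(\sum_{\lambda\gtrsim K}\alpha_\lambda\Big)^{1/2}\Big(\sum_\mu\mu\|v_\mu\|_S^2\Big)^{1/2}.$$

**Proof.** Put $\gamma_\mu=\mu^{1/2}\|v_\mu\|_S$. Suppose that $\Pi_\theta$ falls on a high frequency, say $u_\lambda$. Use Lemma 5.2 with $m_R$ on $v_\mu$. By (5.9)–(5.11), the term is
$$\lesssim\kappa\,\theta^{1/2}(\mu/\lambda)^{1/2}\gamma_\mu\alpha_\lambda^{1/2},$$
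and Schur's test applies.

Suppose that $\Pi_\theta$ falls on $v_\mu$. Put $m_R$ on $u_\lambda$, and sum over $\lambda\sim\lambda'$ inside the time integral using (5.11). For fixed $\mu,\theta$, this gives
$$\lesssim\kappa\,\theta^{1/2}\gamma_\mu\Big(\sum_{\lambda\gtrsim K,\ \lambda\ge\mu}\lambda^{-2}\|m_R(\Pi_*u_\lambda)\|_{L^2_t}^2\Big)^{1/2}.$$
Sum over $\mu$ by Cauchy–Schwarz and (5.10), and then over $\theta$. ∎

The next lemma handles a low-frequency input that carries the largest modulation. Its proof uses the equation a second time.

**Lemma 5.4.** *Fix $L\ge2$, and let $u=u^k$ with $k=0$ or $1$. For $\mu\ge2$ we can write $\Pi_\theta u_\mu=u'_{\mu,\theta}+u''_{\mu,\theta}$, with both pieces Fourier supported in the support of $\Pi_\theta P_\mu$, so that*
$$\sum_\mu\|u'_{\mu,\theta}\|_{L^2_{t,x}}^2\lesssim\theta^{-5/2}\Theta_L,\qquad\sum_\mu\mu^{-1}\|u''_{\mu,\theta}\|_{L^1L^\infty}\lesssim\theta^{3/2}L\,\Theta_L.$$

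**Proof.** Put $K=\theta^{10}L$, so that $\sum_{\lambda\gtrsim K}\alpha_\lambda\lesssim\theta^{-1/2}\Theta_L$. For $\mu\ge K/64$, take $u''_{\mu,\theta}=0$. These frequencies satisfy the first bound by (5.9).

Now let $\mu<K/64$, and split
$$i\,\mathbb P\mathcal Q(a^k,a^{k+1})=N^{\rm lo}+N^{\rm hi},\qquad N^{\rm lo}=i\,\mathbb P\mathcal Q(a^k_{\le L'},a^{k+1}_{\le L'})\Big|_{L'=K}.$$
After extension by zero, (4.8) becomes
$$\mathcal Lu_\mu=P_\mu\big(N^{\rm hi}+N^{\rm lo}+H^k+\delta_{t=0}\,u(0)-\delta_{t=1}\,u(1)\big).$$
Let $\mathcal G$ be the Fourier multiplier $\Pi_\theta\mathcal L^{-1}$. We take $u'_{\mu,\theta}=\mathcal GP_\mu N^{\rm hi}$, and let $u''_{\mu,\theta}$ be $\mathcal G$ applied to the other terms.

Only inputs with $\lambda\sim\lambda'\gtrsim K$ and $\lambda,\lambda'\ge\mu$ contribute to $P_\mu N^{\rm hi}$. By (4.5) with $M=\theta^2\mu$,
$$\|P_\mu\mathcal G^*\phi\|_S\lesssim\theta^{-1}\mu^{-1/2}\|\phi\|_{L^2_{t,x}}.$$
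Duality and Lemma 5.3 therefore give $\sum_\mu\|u'_{\mu,\theta}\|_{L^2_{t,x}}^2\lesssim\theta^{-2}\sum_{\lambda\gtrsim K}\alpha_\lambda$, as required.

The operator $\mathcal G$ is convolution in time with $\chi(\theta^2\mu t)e^{-it|\nabla|}$, where $|\chi(t)|\lesssim\langle t\rangle^{-10}$. At frequency $\mu$, the $L^\infty$ operator norm of $e^{-it|\nabla|}$ is $O(\langle\mu t\rangle^3)$. So $\mathcal G$ has norm $O(\theta^{-8}\mu^{-1})$ on $L^1L^\infty$ at this frequency, and the same bound applies to the point masses in time.

Use (5.2) for $N^{\rm lo}$. For the other terms use Bernstein's inequality, (5.1) and (4.6). We obtain
$$\sum_\mu\mu^{-1}\|u''_{\mu,\theta}\|_{L^1L^\infty}\lesssim\theta^{-8}\Big(K\Theta_K+\sum_{2\le\mu\le K}(\mu\Theta_\mu+1)\Big)\lesssim\theta^{-8}K\Theta_K.$$
Finally, $K\Theta_K\le\theta^{19/2}L\Theta_L$. ∎

### 5.3. Proof of Proposition 4.3

We apply Lemma 4.2 to each $u^0_\lambda$ with $\lambda\ge L$. To choose the weights, put
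$$c_\lambda(t)=\|u_\lambda^0(t)\|_2+\frac\kappa\lambda,\qquad n_{\mu,\theta}=\mu^{-1}\pi_{\mu,\theta}*m_R(\Pi_*u_\mu)^2,\qquad n=\sum_{\mu,\theta}\mu^{-1}\pi_{\mu,\theta}*\|u''_{\mu,\theta}\|_\infty.$$
The last two expressions are also summed over the finitely many choices of $u$ and $\Pi_*$. By (4.6), (5.10) and Lemma 5.4,
$$\sum_\lambda c_\lambda(t)^2\lesssim\kappa^2,\qquad\int n_{\mu,\theta}\lesssim\mu\alpha_\mu,\qquad\int n\lesssim L\Theta_L.$$
By (5.1) and Cauchy–Schwarz,
$$\sum_{\lambda\ge L}\lambda^{-1}\int_Ic_\lambda\|H^0_\lambda\|_2\lesssim\kappa^2\Theta_L.\tag{5.12}$$

Define
$$\rho_\lambda=1+\frac{\|H_\lambda^0\|_2}{c_\lambda}+n+\kappa^{-1}\sum_{\mu\le\lambda}\sum_\theta\theta^{1/2}(\lambda/\mu)^{1/2}n_{\mu,\theta}.$$
Then
$$\sum_{\lambda\ge L}\lambda^{-1}\|\rho_\lambda^{1/2}u_\lambda^0\|_{L^2_{t,x}}^2\lesssim\kappa^2\Theta_L+\kappa\sum_{\lambda\ge L}\sum_{\mu\le\lambda}(\mu/\lambda)^{1/2}\alpha_\mu\lesssim\kappa\,\Theta_L.$$
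By Lemma 4.2 and duality in $\ell^2$, it remains to prove
$$\sum_{\lambda\ge L}\Big|\int_I(\mathcal Lu_\lambda^0,v_\lambda)_{L^2}\,dt\Big|\lesssim(\kappa\,\Theta_L)^{1/2}\tag{5.13}$$
whenever
$$\|v_\lambda\|_S+\|\rho_\lambda^{1/2}v_\lambda\|_{L^2_{t,x}}\le\lambda^{-1/2}\gamma_\lambda,\qquad\sum_\lambda\gamma_\lambda^2\le1.$$

The contribution of $H^0$ is at most $\sum_\lambda\gamma_\lambda(\lambda^{-1}\int c_\lambda\|H_\lambda^0\|_2)^{1/2}$, which is $O(\kappa\Theta_L^{1/2})$ by (5.12). The terms of the first type in (5.8) have output frequency at least $L$, so Lemma 5.3 with $K=L$ gives the same bound. For the terms $\mu^{-1}\mathcal N(u_\mu,u_{\lambda'},v_\lambda)$ there are three cases.

*Case A: $\Pi_\theta$ falls on $v_\lambda$.* Use Lemma 5.2 with $m_R$ on $u_\mu$. By (5.9)–(5.11), the term is
$$\lesssim\kappa\,\theta^{1/2}(\mu/\lambda)^{1/2}\alpha_\mu^{1/2}\gamma_\lambda.$$
Since $\mu/\lambda\le\min(1,\mu/L)$, Schur's test bounds the sum by $C\kappa\Theta_L^{1/2}$.

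*Case B: $\Pi_\theta$ falls on $u_{\lambda'}$.* Again put $m_R$ on $u_\mu$. By (5.9), the term is
$$\lesssim\theta^{1/2}\|u_{\lambda'}\|_S\Big(\int n_{\mu,\theta}\|v_\lambda\|_2^2\,dt\Big)^{1/2}.$$
Cauchy–Schwarz in $(\mu,\theta)$ and the definition of $\rho_\lambda$ bound the sum over these indices by
$$C\kappa^{1/2}\|u_{\lambda'}\|_S\|\rho_\lambda^{1/2}v_\lambda\|_{L^2_{t,x}}\lesssim\kappa^{1/2}\alpha_{\lambda'}^{1/2}\gamma_\lambda.$$
The sum over $\lambda'\sim\lambda\ge L$ is $O((\kappa\Theta_L)^{1/2})$.

*Case C: $\Pi_\theta$ falls on $u_\mu$.* Use the decomposition of Lemma 5.4. For $u'_{\mu,\theta}$, put $m_R$ on $v_\lambda$. Sum over $\lambda\sim\lambda'$ inside the time integral using (5.11), and then over $\mu$ using (5.10). For each $\theta$, the result is
$$\lesssim\kappa\,\theta^{3/2}\Big(\sum_\mu\|u'_{\mu,\theta}\|_{L^2_{t,x}}^2\Big)^{1/2}\Big(\sum_\lambda\lambda\|v_\lambda\|_S^2\Big)^{1/2}\lesssim\kappa\,\theta^{1/4}\Theta_L^{1/2},$$
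which is summable in $\theta$.

For $u''_{\mu,\theta}$, use Hölder's inequality in $L^\infty_x\times L^2_x\times L^2_x$. The total contribution is
$$\lesssim\kappa\sum_{\lambda\ge L}\int n\|v_\lambda\|_2\,dt\le\kappa\Big(\int n\Big)^{1/2}\sum_{\lambda\ge L}\lambda^{-1/2}\gamma_\lambda\lesssim\kappa\,\Theta_L^{1/2}.$$
This proves (5.13). ∎

## Appendix A. Miscellaneous Lemmas

**Lemma A.1.** *Let $A$ be a connection on $I\times\mathbb R^4$ with $\|A\|_{L^\infty\dot H^1}+\|\partial_ta\|_{L^\infty L^2}\le\kappa$. There is a gauge transformation $g$, with $\nabla_{t,x}g\in L^\infty L^4$ and $g(0)$ determined by $a(0)$, such that $g\cdot A$ has divergence-free spatial part and satisfies the same bound with $C\kappa$. It solves (1.1) wherever $A$ does.*

**Proof.** For each $t$, the spatial curvature is $O(\kappa)$ in $L^2$. Uhlenbeck's theorem [22], applied on an exhausting sequence of balls, gives $g(t)$ with $\nabla g(t)\in L^4$ such that $b(t)=g(t)\cdot a(t)$ is divergence-free and $\|b(t)\|_{\dot H^1}\lesssim\kappa$.

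For two times, put $h=g(t_2)g(t_1)^{-1}$ and $\eta=g(t_2)(a(t_2)-a(t_1))g(t_1)^{-1}$. Then
$$\nabla h=hb(t_1)-b(t_2)h+\eta,\qquad\Delta h=\partial_jh\,b_j(t_1)-b_j(t_2)\partial_jh+\operatorname{div}\eta.$$
The map $W\mapsto\nabla\Delta^{-1}(W_jb_j(t_1)-b_j(t_2)W_j)$ is a contraction on both $L^2$ and $L^4$. Hence $\|\nabla h\|_2\lesssim\kappa|t_2-t_1|$.

Multiply $g(t)$ by a constant so that $g(t)g(0)^{-1}-1\in L^4$. Then
$$\|h-1\|_{\dot H^1}+\|b(t_2)-b(t_1)\|_2\lesssim\kappa|t_2-t_1|.$$
This bounds $\partial_tg\,g^{-1}$ in $L^\infty\dot H^1$ and $\partial_tb$ in $L^\infty L^2$. Finally, the weak formulation $\int\langle F^{\alpha\beta},D_\alpha\phi_\beta\rangle=0$ extends by density to the test forms $g^{-1}\phi g$, so it is preserved. ∎

The next lemma solves the Gauss law while preserving vanishing on balls. Such operators are used for Yang–Mills data in [18].

**Lemma A.2.** *Let $a\in C_c^\infty(B_9)$ be small in $L^4$. There is a linear operator $\mathcal T_a$, acting on sources supported in $\overline{B_9}$, with $D_j(\mathcal T_ah)_j=h$ and the following properties.*

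1. *It is bounded $H^{-1}\to L^2$, $W^{-1,p}\to L^p$ and $L^p\to W^{1,p}$, uniformly in $a$. It also maps $H^{m-1}\to H^m$, with smooth dependence on $a$.*
2. *For $R=4,5$, the restriction of $\mathcal T_ah$ to $B_R$ depends only on $a$ and $h$ on $B_R$, and the three uniform bounds hold on $B_R$.*
3. *If $a$ and $h$ depend on time, then*
$$\partial_t(\mathcal T_ah)=\mathcal T_a\big(\partial_th-[\partial_ta_j,(\mathcal T_ah)_j]\big).\tag{A.1}$$

**Proof.** Choose $\zeta\in C_c^\infty(B_1)$ with integral $1$, and set
$$\mathcal Th(x)=\int h(y)\frac{x-y}{|x-y|^4}\int_0^\infty\zeta\Big(y-\tau\frac{x-y}{|x-y|}\Big)\tau^3\,d\tau\,dy.$$
This is the regularized Poincaré operator. It satisfies $\operatorname{div}\mathcal Th=h$ and is a pseudodifferential operator of order $-1$ [7]. For $y\in B_{10}$ and large $x$, its kernel and all derivatives of the kernel are $O(|x|^{-3})$. Since $p>4/3$, it has the bounds in (1).

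The kernel vanishes unless $y$ lies between $x$ and a point of $B_1$. This gives the locality in (2) for $\mathcal T$. The bounds on $B_R$ follow by extending the source.

By Hölder's and Sobolev's inequalities, $\mathcal R_ah=[a_j,(\mathcal Th)_j]$ has norm $O(\|a\|_4)$ on $H^{-1}$, $W^{-1,p}$ and $L^p$, both globally and on $B_R$. Take $\mathcal T_a=\mathcal T(1+\mathcal R_a)^{-1}$. The Neumann series gives the uniform bounds and the locality. Higher regularity follows because $\mathcal R_a$ gains one derivative, and (A.1) follows by differentiation. ∎
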